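\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pb}{\bar{\mathfrak{p}}}
\newcommand{\etBr}{\textup{\'et},\mathrm{Br}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Enriques surfaces and the Brauer--Manin obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rational points of an Enriques surface over a number field are expected to be dense in its \'etale Brauer--Manin set. We prove this for an explicit Enriques surface over $\Q(\sqrt{-7})$ with Zariski-dense rational points. On this surface, the Brauer--Manin obstruction is already the only obstruction to weak approximation.

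We then construct, for every finite $2$-group $G$, a smooth projective variety with geometric fundamental group $G$ whose rational points are Zariski-dense and dense in the \'etale Brauer--Manin set. The results are unconditional.
\end{abstract}

\section{Introduction}

The aim of this paper is to determine which adelic points can be approximated by rational points on an Enriques surface, and on some varieties of higher dimension with finite fundamental group.

A smooth projective variety $Z$ over a number field $K$ satisfies \textit{weak approximation} if $Z(K)$ is dense in $Z(\A_K)=\prod_v Z(K_v)$. If $Z$ has a rational point and is not geometrically simply connected, this always fails, even after discarding finitely many places \cite{Minchev} (see also \cite{Harari}). One then asks whether $Z(K)$ is dense in the \'etale Brauer--Manin set, or in the Brauer--Manin set:
\[
Z(K)\subset Z(\A_K)^{\etBr}\subset Z(\A_K)^{\Br}\subset Z(\A_K).
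\]

Skorobogatov \cite{SkoConj} conjectured that the rational points of a K3 surface are dense in its Brauer--Manin set. Applied to the twists of the K3 cover of an Enriques surface, his conjecture predicts the following.

\begin{conjecture}\label{conj}
If $Y$ is an Enriques surface over a number field $K$, then $Y(K)$ is dense in $Y(\A_K)^{\etBr}$.
\end{conjecture}

In general the Brauer--Manin set is too large, both for weak approximation \cite{HS} and for the Hasse principle \cite{VAV,BBMPV}. On the positive side, after a finite extension of $K$ the rational points of $Y$ are Zariski-dense, by Bogomolov and Tschinkel \cite{BT}, and $Y$ has the weak Hilbert Property, by Gvirtz-Chen and Mezzedimi \cite{GM}. To our knowledge, Conjecture \ref{conj} has not been proved for any Enriques surface with a rational point. Our first result does so.

\begin{theorem}\label{thm:enriques}
Let $K=\Q(\sqrt{-7})$ and $\lambda=(1-3\sqrt{-7})/2$. Let $E$ be the elliptic curve $y^2=x(x-1)(x-\lambda)$, let $t=(\lambda,0)\in E(K)$, and let $X$ be the Kummer surface of $E\times E$. Let $\pi:X\to Y$ be the quotient by the fixed-point-free involution
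\[
\varepsilon:(P,Q)\longmapsto (t-P,\ Q+t).
\]
Then $Y(K)$ is dense in $Y(\A_K)^{\Br}$, and this set equals $\pi(X(\A_K))$.
\end{theorem}

The same argument applies to other fundamental groups, including non-abelian ones.

\begin{theorem}\label{thm:groups}
For every finite $2$-group $G$ there is a smooth projective geometrically connected variety $Z$ of positive dimension over $K=\Q(\sqrt{-7})$, with geometric fundamental group $G$, such that $Z(K)$ is Zariski-dense in $Z$ and dense in $Z(\A_K)^{\etBr}$.
\end{theorem}

The proofs have two parts. In Section \ref{sec:kummer} we show that $X$ satisfies weak approximation, by moving any finite family of local points onto a single rational curve. In Section \ref{sec:quotients} we show that no non-trivial twist of the cover has an adelic point. The second part works because $E$ has potentially ordinary reduction above $2$. The same feature causes the main difficulty in the first part, since the groups of $2$-adic points of $E$ and of its twists are then not cyclic over the endomorphism ring.

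The closest earlier results on K3 surfaces concern $p$-adic density. Swinnerton-Dyer \cite{SD} proved $2$-adic density on certain diagonal quartics by alternating between two elliptic fibrations. Pannekoek \cite{Pannekoek} treated Kummer surfaces of squares of elliptic curves; see \cite{KNS} for recent work on split Kummer surfaces. Our use of cyclic modules adapts Pannekoek's idea of using twists whose groups of local points are procyclic.

\section{Background}

Here we recall the standard results that we use, and describe the curve $E$ and the surface $X$.

\paragraph{Notation}

From now on $K=\Q(\sqrt{-7})$, $\alpha=(1+\sqrt{-7})/2$ and $\OO=\Z[\alpha]$. The ring $\OO$ is principal, its units are $\pm1$, and $2=\alpha\bar\alpha$. We put $\p=(\alpha)$ and $\pb=(\bar\alpha)$, so that $K_\p=\Q_2$. The other finite places are called \textit{odd}. Since $3$ and $5$ are inert, odd places have norm at least $7$. We use the same letter for a finite place, its prime ideal and its valuation.

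We write $\widehat\OO=\prod_w\OO_w$, and $g_w$ for the $w$-component of $g\in\SL_2(\widehat\OO)$. By strong approximation, $\SL_2(\OO)$ is dense in $\SL_2(\widehat\OO)$.

\paragraph{Descent}

Let $G$ be a finite group and $f:V\to Z$ a $G$-torsor. Each homomorphism $\rho:\Gal(\bar K/K)\to G$ defines a twist $f_\rho:V_\rho\to Z$, with
\[
V_\rho(K_v)=\{q\in V(\bar K_v):\ \gamma(q)=\rho(\gamma)^{-1}q\ \text{ for all }\gamma\in\Gal(\bar K_v/K_v)\}.
\]
By descent \cite[Ch.~5]{SkoBook} and the definition of the \'etale Brauer--Manin set,
\begin{equation}\label{eq:descent}
Z(K)\subset Z(\A_K)^{\etBr}\subset\bigcup_\rho f_\rho(V_\rho(\A_K)).
\end{equation}

\paragraph{K3 surfaces}

Every birational self-map of a K3 surface is an automorphism. If $D$ is a nef divisor on a K3 surface with $D^2=0$, and $D$ has degree $1$ on some curve, then $|D|$ is a base-point-free pencil of curves of genus $1$ \cite[Ch.~2]{Huybrechts}.

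\paragraph{The curve $E$}

Put $F(x)=x(x-1)(x-\lambda)$. From $\alpha^2=\alpha-2$ one gets
\[
\lambda=\alpha^4=2-3\alpha,\qquad 1-\lambda=\bar\alpha^4 .
\]
The equation $y^2=F(x)$ has discriminant $2^{12}$ and $j$-invariant $-15^3$. So $E$ has good reduction at odd places and has complex multiplication by $\OO$. We normalize the action so that $a\in\OO$ multiplies invariant differentials by $a$. The torsion of $E(\bar K)$ is isomorphic to $K/\OO$, hence all its finite submodules are cyclic.

The substitution $x=-4r$, $y=8s+4r$ turns the quadratic twist $y^2=-F(x)$ into
\begin{equation}\label{eq:good}
s^2+rs=r^3+\tfrac{\lambda}{4}r^2+\tfrac{\lambda}{16}r .
\end{equation}
This equation is $\p$-integral of discriminant $1$, so it has good reduction at $\p$.

Let $v$ be a finite place and $d\in K_v^*$. We write $M(d)$ for the set consisting of the origin $O$ and of the points of $E$ with $x\in K_v$ and $y\in\sqrt d\,K_v$. It is the group of $K_v$-points of a quadratic twist of $E$. Being a profinite $\OO$-module, it is a product $\prod_w M(d)_w$ of $\OO_w$-modules. We write $R_w$ for the $w$-component of $R\in M(d)$.

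\begin{lemma}\label{lem:modules}
Let $M=M(d)$.
\begin{itemize}
\item[(a)] The module $M_w$ is cyclic, unless $w=v$ divides $2$. In that case it is the direct sum of a copy of $\OO_v$ and of a finite cyclic module.
\item[(b)] A point $R\in M$ belongs to $M_v$ if $v$ is odd and $v(x(R))<0$, or if $v=\p$ and $v(x(R))<2$.
\end{itemize}
\end{lemma}

\begin{proof}
The logarithm identifies an open submodule of $M$ with $\OO_v$. So $M$ is the direct sum of a copy of $\OO_v$ and of its torsion, which is finite and hence cyclic. For (a) it remains to see that $E[v]\not\subset M$ when $v$ is odd. The $x$-coordinates of the non-zero points of $E[v]$ generate the ray class field of $K$ modulo $v$ \cite[Theorem II.5.6]{Silverman}. This field has degree $(Nv-1)/2>1$, and it is totally ramified at $v$ because $K$ has class number $1$. So it does not embed in $K_v$.

In case (b), $R$ lies in the formal group of a model with good reduction, over a finite extension of $K_v$. A generator $\varpi$ of $v$ acts on this formal group by an integral power series with linear coefficient $\varpi$. Thus $\varpi^nR\to O$, which means that $R\in M_v$.
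\end{proof}

We have $1+\bar\alpha^2=-\alpha$ and $F(-\alpha)=(2\bar\alpha)^2$. The halves of $(1,0)$ have $x$-coordinates $1\pm\sqrt{1-\lambda}$, so the point
\[
\tau=(-\alpha,2\bar\alpha)\in E(K)
\]
satisfies $2\tau=(1,0)$. By Lemma \ref{lem:modules}(b), $\tau$ generates $E[\alpha^2]$ and $(1,0)$ generates $E[\alpha]$.

\paragraph{The surface $X$}

The K3 surface $X$ is the minimal resolution of $(E\times E)/\{\pm1\}$. It is birational to
\[
z^2=F(x_1)F(x_2).
\]
We write $\Aut(X)$ for its group of $K$-automorphisms. The group $\SL_2(\OO)$ and the translations by $2$-torsion points act on $X$. The equation $\varepsilon(P,Q)=\pm(P,Q)$ has no solution, so $\varepsilon$ acts freely and $Y$ is an Enriques surface. This construction of Enriques surfaces is due to Lieberman.

For $a,b\in\{0,1,\lambda,\infty\}$, let $L_{ab}$ be the exceptional curve over $(x_1,x_2)=(a,b)$. Let $C'_a$ and $C_b$ be the strict transforms of the reduced curves $x_1=a$ and $x_2=b$. These $24$ curves are isomorphic to $\PP_1$ over $K$, and $x_1$ is a coordinate on $C_b$. The curve $L_{ab}$ meets each of $C'_a$ and $C_b$ transversally in one point, and there are no other intersections among them. We put
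\[
L=L_{\infty\infty},\qquad C=C_\infty .
\]

\begin{remark}\label{rmk:symmetry}
The conjugate polynomial satisfies $\bar F(1-x)=-F(x)$, so the conjugate of $E$ is a quadratic twist of $E$. Twisting does not change the Kummer surface, and we obtain a semilinear automorphism
\[
(x_1,x_2,z)\longmapsto(1-\bar x_1,\ 1-\bar x_2,\ -\bar z)
\]
of $X$. It preserves $L$ and $C$, commutes with $\varepsilon$, and conjugates $g\in\SL_2(\OO)$ to $\bar g$. Statements at $\pb$ will therefore follow from those at $\p$. The same symmetry shows that $(0,0)$ generates $E[\bar\alpha]$.
\end{remark}

\section{Weak approximation for the K3 cover}\label{sec:kummer}

\begin{theorem}\label{thm:kummer}
The set $X(K)$ is dense in $X(\A_K)$.
\end{theorem}

The proof needs some automorphisms of $X$ that do not come from $E\times E$. We construct them directly. For a systematic study of automorphisms of product Kummer surfaces, see \cite{KK}.

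\subsection{Automorphisms}

\begin{lemma}\label{lem:sigma}
There exists $\sigma\in\Aut(X)$ with $\sigma(C)=L$.
\end{lemma}

\begin{proof}
The divisor
\[
D=C_\infty+L_{\infty\infty}+C'_\infty+L_{\infty1}+C_1+L_{01}+C'_0+L_{0\infty}
\]
is a cycle of $(-2)$-curves, so it is nef and $D^2=0$. Let $\Delta\subset X$ be the image of the diagonal of $E\times E$. Among the $24$ curves above, it meets only the four $L_{aa}$, once each. Hence $D\cdot\Delta=D\cdot L_{\infty0}=1$.

So $|D|$ is an elliptic fibration over $K$ with sections $\Delta$ and $L_{\infty0}$, and a translation in it maps $\Delta$ to $L_{\infty0}$. Finally, an element of $\SL_2(\OO)$ maps $C$ to $\Delta$, and a translation by a $2$-torsion point maps $L_{\infty0}$ to $L$.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $e=(e_1,e_2,e_3)$ and $e'=(e'_1,e'_2,e'_3)$ be two orderings of $\{0,1,\lambda\}$. Put $a_i=e_i-e_3$, $b_i=e'_i-e'_3$ and
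\[
m=\frac{(x_1-e_1)(x_2-e'_1)}{(x_1-e_2)(x_2-e'_2)},\qquad k=\frac{b_1-mb_2}{a_1-ma_2}.
\]
There exists $\theta=\theta_{e,e'}\in\Aut(X)$ acting on $(x_1,x_2)$ by
\begin{equation}\label{eq:theta}
x'_1=e'_3+k(x_1-e_3),\qquad x'_2=e_3+k^{-1}(x_2-e'_3).
\end{equation}
It preserves $L$ and $C$, and maps $C_{e'_3}$ to $C_{e_3}$. On $C$ it is the affine map sending $e_1$ to $e'_1$ and $e_2$ to $e'_2$.
\end{lemma}

\begin{proof}
Put $\xi=x_1-e_3$, $\eta=x_2-e'_3$, $A=a_1-ma_2$ and $B=b_1-mb_2$. The definition of $m$ reads
\[
(1-m)\xi\eta-B\xi-A\eta+a_1b_1-ma_2b_2=0 .
\]
The functions $\xi'=k\xi$ and $\eta'=\eta/k$ satisfy $\xi'\eta'=\xi\eta$, $A\xi'=B\xi$ and $B\eta'=A\eta$. Substituting, we find
\[
(\xi'-b_1)(\eta'-a_1)=m(\xi'-b_2)(\eta'-a_2).
\]
Therefore \eqref{eq:theta} is birational, and its inverse is obtained by exchanging $e$ and $e'$. Moreover
\begin{align*}
F(x_1)F(x_2)&=m\xi\eta\,(\xi-a_2)^2(\eta-b_2)^2,\\
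F(x'_1)F(x'_2)&=m\xi\eta\,(\xi'-b_2)^2(\eta'-a_2)^2 .
\end{align*}
So \eqref{eq:theta} lifts to a birational self-map $\theta$ of $X$ over $K$, which is an automorphism.

At the point $(\infty,\infty)\in\PP_1\times\PP_1$ we have $m=1$, and $k$ is regular and non-zero. Thus \eqref{eq:theta} is regular at this point and fixes it. The only curve of $X$ above it is $L$, so $\theta(L)=L$.

The function $k$ is also regular and non-zero at the generic points of $C$ and $C_{e'_3}$. On these two curves we find, respectively,
\begin{align*}
x'_2&=\infty, & \xi'&=\frac{b_1(\xi-a_2)-b_2(\xi-a_1)}{a_1-a_2},\\
x'_2&=e_3, & \xi'&=\frac{b_1b_2(a_1-a_2)\,\xi}{(a_1b_2-a_2b_1)\xi+a_1a_2(b_1-b_2)} .
\end{align*}
In both cases $\xi'$ is non-constant, and the remaining assertions follow.
\end{proof}

\begin{remark}\label{rmk:affine}
The maps induced on $C$ include $x\mapsto x/\lambda$ and the reflections
\[
x\mapsto1-x,\qquad x\mapsto\lambda-x,\qquad x\mapsto1+\lambda-x .
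\]
Hence every translation of $C$ by an element of $\Z+\Z\lambda=\Z+3\OO$ is induced by an automorphism of $X$ that preserves $L$.
\end{remark}

\subsection{Local points}

Let $v$ be a finite place. A point $q\in X(K_v)$ outside the exceptional curves is given by a pair $(P,Q)\in M(d)^2$, for some $d\in K_v^*$. The pair is unique up to sign and does not lie in $E[2]^2$. A point on an exceptional curve is given by a pair $(P,Q)\in E[2]^2$ and a tangent direction $\delta\in\PP_1(K_v)$. The point $q$ lies on $C_b$ if and only if $x(Q)=b$ and, in the exceptional case, $\delta=[1:0]$.

We let $g\in\SL_2(\widehat\OO)$ act on $(P,Q)$ through the $\widehat\OO$-module structure, and on $\delta$ through $g_v$. This extends the action of $\SL_2(\OO)$ on $X(K_v)$, and $g\mapsto gq$ is continuous for each $q$. We shall use two elementary facts.
\begin{itemize}
\item The group $\SL_2(\OO_v)$ is transitive on $\PP_1(K_v)$.
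\item Of two elements of a cyclic $\OO_w$-module, one is a multiple of the other. So some element of $\SL_2(\OO_w)$ sends the pair to one whose second entry is zero.
\end{itemize}

Let $H$ be the free product of $\SL_2(\widehat\OO)$ and of the stabilizer of $L$ in $\Aut(X)$. It acts on $X(K_v)$ for all finite $v$ at once, and preserves each $L(K_v)$.

At the place $\p$ we need to know the untwisted group precisely.

\begin{lemma}\label{lem:dyadic}
Let $v=\p$, and let $N\subset E(K_v)$ consist of $O$ and of the points with $v(x)<0$. Then $N$ is a submodule isomorphic to $\OO_\p$, and
\[
E(K_v)=N\oplus E[\alpha^2\bar\alpha].
\]
Every point outside $N\oplus E[2]$ has $v(x)\in\{1,3\}$.
\end{lemma}

\begin{proof}
The set $N$ is an open subgroup, and it is contained in $E(K_v)_\p$ by Lemma \ref{lem:modules}(b). As $\OO_\p=\Z_2$, it is a submodule. It has no point of order $2$, so it is free of rank $1$.

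Let $P\notin N\cup E[2]$ and $x=x(P)$. For a root $c$ of $F$ we have
\[
x\bigl(P+(c,0)\bigr)=c+\frac{F'(c)}{x-c}.
\]
Here $v(F'(1))=0$ and $v(F'(0))=v(F'(\lambda))=4$, and the residue field has two elements. So $P+(c,0)\in N$ in each of the following cases: $v(x)=0$ and $c=1$; $v(x)=4$ and $c=\lambda$; $v(x)>4$ and $c=0$. The case $v(x)=2$ cannot occur, because then
\[
F(x)/x^2=(x-1)(1-\lambda/x)\equiv-1\pmod 4 .
\]
This proves the last assertion.

The $2$-descent map $P\mapsto x(P)\in K_v^*/K_v^{*2}$ is a homomorphism, which sends $(0,0)$ to the square $\lambda$. If $P\notin N\oplus E[2]$, the images of $P$ and $\tau$ both have odd valuation. The image of $P-\tau$ then has even valuation, so $P-\tau\in N\oplus E[2]$. Since $\tau$ and $E[2]$ generate $E[\alpha^2\bar\alpha]$, the decomposition follows.
\end{proof}

\begin{proposition}\label{prop:local}
For every finite place $v$, every $H$-orbit in $X(K_v)$ meets $C$.
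\end{proposition}

\begin{proof}
Let $q\in X(K_v)$ be given by $(P,Q)\in M(d)^2$, and by $\delta$ in the exceptional case.

\emph{Case $v$ odd.} All the modules $M(d)_w$ are cyclic. If $q$ is not exceptional, we choose each $g_w$ so as to make $Q_w$ zero. If $q$ is exceptional, we do this for $w\mid2$, and choose $g_v$ with $g_v\delta=[1:0]$. Then $gq\in C$.

\emph{Case $v\mid 2$.} By Remark \ref{rmk:symmetry} we may take $v=\p$. We proceed in four steps.

(1) Suppose that $q\in C_b$ with $b\neq\infty$. By Lemma \ref{lem:theta} we may assume that $b=0$, so that $Q\in E[\bar\alpha]$. As $M(d)_{\pb}$ is cyclic, an element of $\SL_2(\OO_{\pb})$ makes $Q$ zero. It does not affect $\delta$, so it moves $q$ to $C$.

(2) If $q$ is exceptional, an element of $\SL_2(\OO_\p)$ moves $\delta$ to $[1:0]$. Then $q$ lies on some $C_b$, and we conclude by (1). From now on $q$ is not exceptional.

(3) Suppose that $P_\p$ and $Q_\p$ lie in $N'\oplus E[\alpha]$, for some submodule $N'\cong\OO_\p$. We choose $g_\p$ to make the $N'$-component of $Q$ zero, and $g_w$ to make $Q_w$ zero for $w\neq\p$. Then $gq\in C\cup C_1$, and we conclude by (1).

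By Lemma \ref{lem:modules}(a), this step applies whenever $E[\alpha^2]\not\subset M(d)$. Since $y(\tau)\in K^*$, it applies whenever $d$ is not a square.

(4) Suppose that $d$ is a square, and let $N$ be as in Lemma \ref{lem:dyadic}. The module $E[\alpha^2\bar\alpha]$ is cyclic, so after acting by $\SL_2(\widehat\OO)$ we may assume that $Q\in N$. If $Q=O$ we are done, and if $P\in N\oplus E[2]$ then (3) applies. Otherwise $x_1=x(P)$ and $x_2=x(Q)$ satisfy
\[
v(x_1)\in\{1,3\},\qquad v(x_2)\le-2,
\]
the last inequality because $v(F(x_2))=3v(x_2)$ is even. We now apply an automorphism of Lemma \ref{lem:theta}. Write $u\sim u'$ when $u/u'\in1+4\Z_2$.

If $v(x_1)=1$, take $e=(0,1,\lambda)$ and $e'=(1,0,\lambda)$. Then
\[
m=\frac{x_1(x_2-1)}{(x_1-1)x_2}\sim\frac{x_1}{x_1-1},\qquad
k=-\frac{1-\lambda+m\lambda}{\lambda+m(1-\lambda)}\sim-\frac1m .
\]
So $x'_1=\lambda+k(x_1-\lambda)\equiv1-x_1\equiv3\pmod4$, and $v(F(x'_1))=1$.

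If $v(x_1)=3$, take $e=(0,\lambda,1)$ and $e'=(0,1,\lambda)$. Then
\[
m=\frac{x_1x_2}{(x_1-\lambda)(x_2-1)}\equiv3\pmod 4,\qquad
k=\frac{\lambda+m(1-\lambda)}{1-m(1-\lambda)} .
\]
So $v(k)=-1$. Hence $x'_1=\lambda+k(x_1-1)$ has valuation $-1$, and $v(F(x'_1))=-3$.

In both cases $F(x'_1)$ is not a square. So $\theta(q)$ is given by a pair in $M(d')^2$ with $d'$ not a square, and (3) applies to it.
\end{proof}

To treat several places together, we must be able to act at the places already dealt with, without disturbing the point at $v$. The next proposition allows this.

\begin{proposition}\label{prop:separate}
Let $v\neq(3)$ be a finite place. Every $H$-orbit in $X(K_v)$ contains a point of $C$ which is fixed by $\SL_2(\OO_w)$ for all odd $w\neq v$. If $v\mid2$, the point can be chosen to be fixed by $\SL_2(\OO_w)$ for all $w\neq v$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:local} the orbit contains a point of $C$, given by a pair $(R,O)$. For $w\neq v$, this point is fixed by $\SL_2(\OO_w)$ as soon as $R_w=O$. We may assume that $R\neq O$, and we move $x=x(R)$ by the maps of Remark \ref{rmk:affine}.

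Let $v$ be odd. If $v(x)<0$, then $R=R_v$ by Lemma \ref{lem:modules}(b). Otherwise, since $\Z+3\OO$ surjects onto $\OO/v$, a translation gives $v(x)>0$. Then $R+(0,0)$ is either $O$ or has $x$-coordinate $\lambda/x$, of negative valuation. So $R_w=O$ for all odd $w\neq v$.

Let $v=\p$. After a translation $x\neq0$, and after dividing by a power of $\lambda$ we have $v(x)<0$. Then $R=R_\p$. The case $v=\pb$ is symmetric.
\end{proof}

\subsection{Simultaneous approximation}

\begin{proof}[Proof of Theorem \ref{thm:kummer}]
Let $v_1,\dots,v_n$ be distinct finite places, and let $U_i\subset X(K_{v_i})$ and $U_\infty\subset X(\C)$ be non-empty open sets. We look for a rational point lying in all of them. We order the places so that $(3)$, if it occurs, comes first, and the places above $2$ come last. Put
\[
U=\prod_{i=1}^nU_i,\qquad W=\bigcup_{\phi\in\Aut(X)}\phi(U).
\]

The open set $W$ is stable under $\SL_2(\widehat\OO)$. Indeed, let $q\in W$ and $g\in\SL_2(\widehat\OO)$. If $g'\in\SL_2(\OO)$ is close enough to $g^{-1}$, then $g'gq\in W$, and therefore $gq\in W$. So $W$ is stable under $H$.

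We claim that, for each $j=0,\dots,n$, there is $(q_1,\dots,q_n)\in W$ with $q_1,\dots,q_j\in C$. For $j=0$ there is nothing to prove. Assume the claim for $j-1$. Applying the automorphism $\sigma$ of Lemma \ref{lem:sigma}, we obtain a point of $W$ with $q_1,\dots,q_{j-1}\in L$.

This condition is preserved by $H$. Acting by $H$, we may assume in addition that $q_j$ lies on $C$ and is fixed by $\SL_2(\OO_{v_i})$ for all $i<j$. This follows from Proposition \ref{prop:local} if $j=1$, and from Proposition \ref{prop:separate} and our ordering if $j>1$.

For $i<j$, the point $q_i$ is a direction $\delta_i\in\PP_1(K_{v_i})$ over $(O,O)$. Choose $g\in\SL_2(\widehat\OO)$ with $g_{v_i}\delta_i=[1:0]$ for $i<j$, and with all other components trivial. Then $g$ moves $q_1,\dots,q_{j-1}$ to the point $L\cap C$ and fixes $q_j$. This proves the claim.

We thus have $\phi\in\Aut(X)$ and $q\in\phi(U)$ with all its coordinates on $C$. For a positive integer $l$, let $u_l\in\SL_2(\Z)$ be the map $(P,Q)\mapsto(P,Q+l!\,P)$. As $u_l\to1$ in $\SL_2(\widehat\OO)$, we have $u_lq\in\phi(U)$ for large $l$.

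The curve $u_l(C)$ is the image of the graph of multiplication by $l!$. For large $l$, this multiplication maps any given non-empty open subset of $E(\C)$ onto $E(\C)$. So $u_l(C)$ also meets $\phi(U_\infty)$ for large $l$.

The curve $\phi^{-1}u_l(C)$ is then isomorphic to $\PP_1$ over $K$, and has a local point in each of $U_1,\dots,U_n,U_\infty$. Weak approximation on $\PP_1$ gives the required rational point.
\end{proof}

\section{Free quotients}\label{sec:quotients}

The twists are ruled out by the following lemma.

\begin{lemma}\label{lem:inertia}
Let $v$ be a finite place, and let $\gamma$ belong to the inertia subgroup of $\Gal(\bar K_v/K_v)$. Then no point $q\in X(\bar K_v)$ satisfies $\gamma(q)=\varepsilon(q)$.
\end{lemma}

\begin{proof}
By Remark \ref{rmk:symmetry} we may assume that $v\neq\pb$. Let $E'$ be $E$ if $v$ is odd, and the twist \eqref{eq:good} if $v=\p$. Then $E'$ has good reduction at $v$, the surface $X$ is the Kummer surface of $E'\times E'$, and $\varepsilon$ is given by the same formula. The point $t$ has non-zero reduction: its first coordinate is $\lambda$ in the first case and $-\lambda/4$ in the second, and this is $v$-integral.

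Suppose that $\gamma(q)=\varepsilon(q)$, and let $(P,Q)\in E'(\bar K_v)^2$ lift the image of $q$ in $(E'\times E')/\{\pm1\}$. Then
\[
\gamma(P,Q)=\pm(t-P,\ Q+t).
\]
So $\gamma(Q)-Q=t$ or $\gamma(P)-P=t$. But $\gamma(R)-R$ has zero reduction for every point $R$, a contradiction.
\end{proof}

\subsection{The Enriques surface}

\begin{proof}[Proof of Theorem \ref{thm:enriques}]
Let $(q_v)\in Y(\A_K)^{\Br}$, and let $d_v\in K_v^*/K_v^{*2}$ be the class of the fiber $\pi^{-1}(q_v)$. If $K_v(\sqrt{d_v})/K_v$ were ramified at a finite place $v$, an element of inertia would exchange the two points of this fiber. By Lemma \ref{lem:inertia}, all these extensions are therefore unramified.

Fix a finite place $w$ and a generator $\varpi\in\OO$ of it. The cup product of $\varpi$ with the class of $\pi$ in $H^1(Y,\Z/2\Z)$ gives an element of $\Br(Y)$. Orthogonality to this element is the following relation between Hilbert symbols:
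\[
\prod_v(\varpi,d_v)_v=1 .
\]
The factor at the complex place is trivial. So is the factor at each finite $v\neq w$, since units are norms from unramified extensions. Hence the uniformizer $\varpi$ is a norm from the unramified extension $K_w(\sqrt{d_w})$, and $d_w$ is a square.

So every $q_v$ lifts to $X(K_v)$, and
\[
\pi(X(K))\subset Y(K)\subset Y(\A_K)^{\Br}\subset\pi(X(\A_K)).
\]
The first set is dense in the last by Theorem \ref{thm:kummer}. As $Y(\A_K)^{\Br}$ is closed, both assertions follow.
\end{proof}

\begin{remark}
We do not prove Conjecture \ref{conj} for other Enriques surfaces. For a Lieberman quotient over another field, non-trivial twists of the cover may have adelic points. The action of $\SL_2(\OO)$ does not commute with $\varepsilon$, so the method of Section \ref{sec:kummer} does not apply to such twists.
\end{remark}

\subsection{Other fundamental groups}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
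If $G$ is trivial we take $Z=X$. Otherwise, for each element $s\in G$ of order $2$, put
\[
V_s=\{(q_g)_{g\in G}\in X^G:\ q_{sg}=\varepsilon(q_g)\ \text{ for all }g\in G\}\cong X^{|G|/2}.
\]
The group $G$ acts on $V_s$ by $(hq)_g=q_{gh}$. Let $V=\prod_sV_s$, and let $p_s:V\to X$ be the coordinate of $V_s$ indexed by the identity of $G$. Then
\begin{equation}\label{eq:equivariant}
p_s\circ s=\varepsilon\circ p_s .
\end{equation}
So no element of order $2$ has a fixed point on $V$, and $G$ acts freely. Let $f:V\to Z$ be the quotient. As $V$ is a power of $X$, it is geometrically simply connected. Hence $Z$ is smooth and projective, with geometric fundamental group $G$.

Suppose that $V_\rho(\A_K)\neq\emptyset$ for a homomorphism $\rho:\Gal(\bar K/K)\to G$. If $\rho$ is ramified at a finite place $v$, then $s=\rho(\gamma)$ has order $2$ for some $\gamma$ in the inertia group at $v$. For $q\in V_\rho(K_v)$, equation \eqref{eq:equivariant} gives $\gamma(p_s(q))=\varepsilon(p_s(q))$, which contradicts Lemma \ref{lem:inertia}. So $\rho$ is everywhere unramified. Its image is a $2$-group and $K$ has no unramified quadratic extension, so $\rho$ is trivial.

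By \eqref{eq:descent} we obtain
\[
f(V(K))\subset Z(K)\subset Z(\A_K)^{\etBr}\subset f(V(\A_K)).
\]
The variety $V$ has rational points, and satisfies weak approximation by Theorem \ref{thm:kummer}. So the first set is Zariski-dense in $Z$ and dense in the last set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBMPV} F.~Balestrieri, J.~Berg, M.~Manes, J.~Park and B.~Viray, Insufficiency of the Brauer--Manin obstruction for rational points on Enriques surfaces, in \emph{Directions in Number Theory}, Springer, 2016.

\bibitem{BT} F.~Bogomolov and Yu.~Tschinkel, Density of rational points on Enriques surfaces, \emph{Math. Res. Lett.} 5 (1998).

\bibitem{GM} D.~Gvirtz-Chen and G.~Mezzedimi, A Hilbert irreducibility theorem for Enriques surfaces, \emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem{Harari} D.~Harari, Weak approximation and non-abelian fundamental groups, \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

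\bibitem{HS} D.~Harari and A.~N.~Skorobogatov, Non-abelian descent and the arithmetic of Enriques surfaces, \emph{Int. Math. Res. Not.} (2005).

\bibitem{Huybrechts} D.~Huybrechts, \emph{Lectures on K3 Surfaces}, Cambridge University Press, 2016.

\bibitem{KK} J.~Keum and S.~Kond\=o, The automorphism groups of Kummer surfaces associated with the product of two elliptic curves, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem{KNS} A.~Konstantinou, G.~Navone and H.~Spencer, On the $p$-adic density of rational points on split Kummer surfaces, arXiv:2612.02165 (2026).

\bibitem{Minchev} Kh.~P.~Minchev, Strong approximation for varieties over an algebraic number field, \emph{Dokl. Akad. Nauk BSSR} 33 (1989).

\bibitem{Pannekoek} R.~Pannekoek, On $p$-adic density of rational points on K3 surfaces, preprint (2013).

\bibitem{Silverman} J.~H.~Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves}, Springer, 1994.

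\bibitem{SkoBook} A.~N.~Skorobogatov, \emph{Torsors and Rational Points}, Cambridge University Press, 2001.

\bibitem{SkoConj} A.~N.~Skorobogatov, Diagonal quartic surfaces, \emph{Oberwolfach Report} 33/2009.

\bibitem{SD} P.~Swinnerton-Dyer, Density of rational points on certain surfaces, \emph{Algebra Number Theory} 7 (2013).

\bibitem{VAV} A.~V\'arilly-Alvarado and B.~Viray, Failure of the Hasse principle for Enriques surfaces, \emph{Adv. Math.} 226 (2011).

\end{thebibliography}

\end{document}
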